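\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\td}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{On the existence of non-extremal black lenses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that five-dimensional minimal supergravity admits asymptotically flat, stationary black holes with a connected non-degenerate horizon of any lens space topology $L(p,q)$. They are smooth on and outside the horizon and their exteriors are globally hyperbolic. More generally, we show that every admissible rod structure with pairwise independent rod vectors is realised without conical singularities. The solutions come from harmonic maps whose model maps are assembled from nested solitons.
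\end{abstract}

\maketitle

\section{Introduction}

A black lens is a five-dimensional stationary black hole whose horizon cross-section is a lens space $L(p,q)$ with $p\geq2$. For asymptotically flat black holes with two commuting rotational symmetries, the horizon topology theorems leave three possibilities: $S^3$, $S^1\times S^2$ and the lens spaces~\cite{GS,HY}. The first two are realised by the Myers-Perry black hole~\cite{MP} and the Emparan-Reall black ring~\cite{ER}. The third has proved much harder to realise. The explicit vacuum candidates of~\cite{Evslin,ChenTeo} are singular, and Lucietti and Tomlinson showed that the simplest lens rod structure carries no regular vacuum solution~\cite{LT}.

Regular black lenses were discovered in minimal supergravity, which is Einstein-Maxwell theory with a Chern-Simons term. Kunduri and Lucietti found one with horizon $L(2,1)$~\cite{KLlens}, and Tomizawa and Nozawa extended this to $L(p,1)$~\cite{TN}. These solutions are supersymmetric and therefore extremal. By the classification of Breunh\"older and Lucietti, no other lens spaces occur for supersymmetric solutions with these symmetries~\cite{BL}. This raises two questions, which to our knowledge have remained open. Does the theory contain a single black lens at non-zero temperature? Is there any restriction on $q$? Solution generating methods have produced a non-extremal black hole with non-trivial exterior topology, but its horizon is spherical~\cite{ST}. Non-extremal lenses do appear as saddles of the gravitational index, but those metrics are complex~\cite{CRT}. Khuri and Rainone obtained general $L(p,q)$ horizons in a different setting, with Kaluza-Klein matter coming from higher dimensions~\cite{KR}.

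Weinstein's theory of singular harmonic maps~\cite{W96,W19} gives existence theorems that do not depend on explicit formulae. It has been applied to five-dimensional vacuum gravity by Khuri, Weinstein and Yamada~\cite{KWY} and to minimal supergravity by Alaee, Khuri and Kunduri~\cite{AKK}. The resulting spacetimes may have conical singularities, and these cannot always be removed, as the four-dimensional multi-black hole problem shows~\cite{HKWX}. In this paper we remove them for a large class of rod structures and so answer both questions. Our main result is the following, where `regular' is meant in the sense of Definition~\ref{def:regular}.

\begin{theorem}\label{th:lens}
For all coprime integers $0<q<p$, five-dimensional minimal supergravity has a regular, asymptotically flat, stationary and biaxisymmetric black hole solution whose horizon is connected and non-degenerate, with cross-section $L(p,q)$.
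\end{theorem}

Thus every topology allowed by~\cite{GS,HY} occurs for a single non-extremal black hole in this theory. We deduce Theorem~\ref{th:lens} from a statement that allows any number of horizons, including none.

\begin{theorem}\label{th:rods}
Every admissible rod structure whose rod vectors are pairwise linearly independent is the rod structure of a regular solution of minimal supergravity.
\end{theorem}

Our starting point is the existence theorem of Kunduri and Lucietti for toric gravitational instantons with a general lens space at infinity~\cite{KL}. Their model map interpolates between exact solutions, and it describes a lens space end by applying a constant $GL(2,\R)$ transformation to a spherical one. In the same way, the harmonic map of a black hole does not distinguish an asymptotically flat end from a lens space end, or a smooth fixed point of the torus from an orbifold point. All four are modelled on the map of Minkowski space. We can therefore insert a small copy of one solution at a fixed point of another and obtain a model map whose tension is not just bounded but has small Newtonian potential. This controls the rod vectors of the resulting harmonic map, including the normalisation that encodes the cone angles. We insert solitons one inside another until the required rods are present, then place small Schwarzschild black holes at the appropriate fixed points. Finally, Brouwer's theorem removes all the conical singularities at once.

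Several ingredients are taken from elsewhere. The idea of combining degenerations of rod structures with a fixed point theorem is due to Li and Sun, who used it for gravitational instantons~\cite{LiSun}. Our solitons are members of the Chong-Cveti\v{c}-L\"u-Pope family~\cite{CCLP}, and solitons of this kind were studied by Comp\`ere, Copsey, de Buyl and Mann~\cite{CCBM}. To prove smoothness at the axes we use the relation between axisymmetric gravity and the self-dual Yang-Mills equations~\cite{Witten,Ward}, a lift by the Hopf map as in Kronheimer's treatment of singular monopoles~\cite{Kronheimer}, and a regularity theorem of Bando and Siu~\cite{BS}. Our black holes are small compared with the 2-cycles that surround them, and we do not obtain them in closed form.

In Section~\ref{sec2} we set up the field equations and determine the rod vectors of the solitons. Section~\ref{sec3} contains the harmonic map formulation, the regularity theory and the model map. The two theorems are proved in Section~\ref{sec4}.

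\section{Toric black holes and solitons}\label{sec2}

\subsection{Field equations and rod structure}

The bosonic fields of minimal supergravity are a Lorentzian metric $\mathbf g$ and a closed 2-form $F$, locally equal to $\td A$. The Lagrangian is
\[
R\star1-\tfrac12F\wedge\star F+\tfrac1{3\sqrt3}A\wedge F\wedge F ,
\]
where the sign of the last term is a choice of orientation. We consider solutions in Weyl-Papapetrou form,
\begin{equation}\label{eq:ansatz}
\begin{aligned}
\mathbf g&=\frac{e^{2\sigma}}{f}(\td\rho^2+\td z^2)-\frac{\rho^2}{f}\td t^2+\lambda_{ij}(\td\phi^i+\omega^i\td t)(\td\phi^j+\omega^j\td t),\\
F&=\td\psi_i\wedge(\td\phi^i+\omega^i\td t)+E\wedge\td t .
\end{aligned}
\end{equation}
Here $i,j=1,2$, the matrix $\lambda$ is positive definite, $f=\det\lambda$, and all the functions and the 1-form $E$ are defined on the half-plane $\rho>0$. If $A=A_t\td t+\psi_i\td\phi^i$, then $E=\td A_t-\omega^i\td\psi_i$.

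For the solutions below, the line $\rho=0$ divides into finitely many intervals. These are \emph{axis rods}, where $\lambda$ has rank one, and \emph{horizon rods}, where it has rank two. A point at which two axis rods meet is a \emph{corner}. The \emph{rod vector} of an axis rod is the vector $v\in\R^2$ in the kernel of $\lambda$, defined up to sign, for which
\begin{equation}\label{eq:norm}
\lim_{\rho\to0}\frac{f\,\lambda(v,v)}{\rho^2e^{2\sigma}}=1 .
\end{equation}
In other words, the length of $v^i\partial_{\phi^i}$ is asymptotic to the distance from the rod. We allow real rod vectors, and make the $\phi^i$ periodic only at the end of the construction. If they have period $2\pi$, a rod is free of conical singularities precisely when $v$ is a primitive vector of $\mathbb Z^2$.

\begin{definition}
A \emph{rod structure} is a sequence of rod vectors $v_0=(0,1),v_1,\dots,v_n=(1,0)$, listed by increasing $z$, in which each consecutive pair is specified either to meet at a corner or to be separated by a horizon rod. It is \emph{admissible} if each $v_i$ is primitive in $\mathbb Z^2$ and $\det(v_{i-1},v_i)=\pm1$ at each corner.
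\end{definition}

The rod lengths are not part of these data. A horizon rod has cross-section $L(p,q)$ if its neighbours have rod vectors $(q,p)$ and $(1,0)$ in some basis of $\mathbb Z^2$~\cite{HY}.

\begin{definition}\label{def:regular}
A solution \eqref{eq:ansatz} with $2\pi$-periodic $\phi^i$ is \emph{regular} if:
\begin{itemize}
\item $(\mathbf g,F)$ extends smoothly over the axis rods and corners, which gives the \emph{exterior}, and it extends smoothly through a bifurcate Killing horizon at each horizon rod, including its endpoints.
\item The end of the exterior is $\R\times(\R^4\setminus\text{ball})$. In Cartesian coordinates there, $\mathbf g$ differs from the Minkowski metric by $O(r^{-2})$ and $F=O(r^{-3})$, and each derivative gains one power of $r^{-1}$.
\item The level sets of $t$ are spacelike Cauchy surfaces for the exterior.
\end{itemize}
\end{definition}

\subsection{Solitons}

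The only explicit solution we need is the ungauged case of~\cite{CCLP}. With $x$ in place of the squared radial coordinate, it reads
\begin{equation}\label{eq:CCLP}
\begin{aligned}
\mathbf g={}&-\td t^2+(x+a^2)\sin^2\theta\,(\td\phi^1)^2+(x+b^2)\cos^2\theta\,(\td\phi^2)^2+\Pi\Big(\frac{\td x^2}{4\Delta}+\td\theta^2\Big)\\
&-\frac{2\mathsf q}{\Pi}\,\beta\,(\td t-\alpha)+\Big(\frac{2m}{\Pi}-\frac{\mathsf q^2}{\Pi^2}\Big)(\td t-\alpha)^2,
\qquad\qquad A=\frac{\sqrt3\,\mathsf q}{\Pi}(\td t-\alpha),
\end{aligned}
\end{equation}
where $m,\mathsf q,a,b$ are constants and
\begin{gather*}
\alpha=a\sin^2\theta\,\td\phi^1+b\cos^2\theta\,\td\phi^2,\qquad \beta=b\sin^2\theta\,\td\phi^1+a\cos^2\theta\,\td\phi^2,\\
\Pi=x+a^2\cos^2\theta+b^2\sin^2\theta,\qquad \Delta=(x+a^2)(x+b^2)+\mathsf q^2+2ab\mathsf q-2mx .
\end{gather*}
The fields are rational in $x$, so they also solve the equations for $x\leq0$. The Killing part of the metric is a rank two perturbation of a diagonal matrix. Computing its determinant, which is $-\rho^2$, and that of its angular block gives
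\begin{equation}\label{eq:dets}
\rho^2=\Delta\sin^2\theta\cos^2\theta,\qquad f=\Big(\Delta+\frac W\Pi\Big)\sin^2\theta\cos^2\theta,
\end{equation}
where $W=2m(x+a^2)(x+b^2)-\mathsf q^2(x+a^2+b^2)$.

In both cases below, $\Delta=y(y+\ell)$ for a translate $y\geq0$ of $x$ and a constant $\ell>0$. Then $z=\frac12(y+\frac\ell2)\cos2\theta$, and the rods are $\theta=\pi/2$, $y=0$ and $\theta=0$, separated by the points $z=\pm\ell/4$.

\begin{example}[Schwarzschild]\label{ex:schw}
Take $a=b=\mathsf q=0$, $\ell=2m>0$ and $y=x-\ell$. Then $\lambda=(y+\ell)\diag(\sin^2\theta,\cos^2\theta)$, while $\omega^i$ and $F$ vanish. The rod vectors $(0,1)$ and $(1,0)$ are separated by the horizon rod $y=0$.
\end{example}

\begin{proposition}\label{prop:soliton}
For $a,b>1$ put $c=a^2+b^2-1$ and
\[
\mathsf q=-\frac{(a^2-1)(b^2-1)}{ab},\qquad 2m=-\frac{\mathsf qc}{ab},\qquad \ell=\frac{c^2}{a^2b^2}-1,\qquad y=x+1 .
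\]
Then \eqref{eq:CCLP} has the form \eqref{eq:ansatz} for $y>0$, and $f/\rho^2$ is a smooth positive function of $(y,\sin^2\theta)$ for $y\geq0$. All three rods are axis rods, with rod vectors $(0,1)$, $k$ and $(1,0)$, where
\begin{equation}\label{eq:k}
k=(k_1,k_2)=\frac1{ab\ell}\big(b(b^2-1),\,a(a^2-1)\big).
\end{equation}
On each rod, the rod vector $v$ satisfies $\mathbf g(v,\cdot)=0$ and $A(v)$ is constant. Moreover, $(a,b)\mapsto k$ is a diffeomorphism from $(1,\infty)^2$ onto $\{k_1>0,\ k_2>0,\ k_1+k_2>1\}$.
\end{proposition}

\begin{proof}
We have $m>0$, and $\ell>0$ because $c>ab$. Also $\Pi>0$ for $y\geq0$. Substitution gives
\[
\Delta=y(y+\ell),\qquad W=y\big(2my+(a^2-1)(b^2-1)\ell\big),
\]
so the claim about $f/\rho^2$ follows from \eqref{eq:dets}. The matrix $\lambda$ is positive definite for large $y$ and its determinant has no zeros in $\rho>0$, so it is positive definite throughout.

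The statements about $\theta=0,\pi/2$ can be read off from \eqref{eq:CCLP}. Let $v=ab\ell\,k$. At $y=0$ we have $\alpha(v)=ab\Pi$ and $\beta(v)=c\Pi+ab\mathsf q$. Hence $A(v)=-\sqrt3\,ab\mathsf q$ there, and
\[
\mathbf g(v,\cdot)=\big[(a^2-1)(b^2-1)+ab\mathsf q\big]\beta-\big[2mab+\mathsf qc\big](\td t-\alpha)=0 .
\]
Furthermore, at $y=0$,
\[
\partial_y\,\mathbf g(v,v)=b^2(b^2-1)^2\sin^2\theta+a^2(a^2-1)^2\cos^2\theta+c(a^2-1)(b^2-1)=a^2b^2\ell\,\Pi .
\]
The squared distance to the rod is $\Pi y/\ell$ to leading order, so $k=v/(ab\ell)$ satisfies \eqref{eq:norm}.

For the last statement let $k_\pm=k_2\pm k_1$. Since $a^2b^2\ell=(c+ab)(c-ab)$, we find
\[
k_\pm=\frac{ab(a\pm b)}{c\pm ab},\qquad \partial_ak_\pm=\frac{b(b^2-1)(2a\pm b)}{(c\pm ab)^2},\qquad \partial_bk_\pm=\frac{a(a^2-1)(a\pm2b)}{(c\pm ab)^2}.
\]
The Jacobian of $(k_+,k_-)$ is $-6a^2b^2(a^2-1)(b^2-1)/(c^2-a^2b^2)^2$, which is non-zero. The function $k_+$ increases strictly in each variable, equals $1$ when $a=1$ or $b=1$, and tends to $a$ as $b\to\infty$. Thus $k_+>1$, and for $M>1$ the level set $k_+=M$ is a graph over $a\in(M,\infty)$. The function $k_-$ is strictly monotone along it because the Jacobian does not vanish. As $a\to\infty$ on this curve, $b\to M$ and $k_-\to M$. By the symmetry $a\leftrightarrow b$, $k_-\to-M$ at the other end. So our map is a bijection onto $\{k_+>1,\ |k_-|<k_+\}$, as required.
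\end{proof}

What matters is that $k$ fills an open set: the direction of the middle rod and its cone angle can be varied independently. Note that $\mathsf q\neq0$ for all of these solitons, so the Maxwell field is essential.

\section{Harmonic map formulation}\label{sec3}

\subsection{The target space}

Let $X$ be the 8-manifold with coordinates $(\lambda_{ij},\psi_i,\chi,\zeta_i)$, where $\lambda$ is symmetric and positive definite. Put $\vartheta=\psi_1\td\psi_2-\psi_2\td\psi_1$ and
\begin{equation}\label{eq:forms}
\Upsilon=\td\chi+\tfrac1{\sqrt3}\vartheta,\qquad \Theta_i=\td\zeta_i+\psi_i\big(\td\chi+\tfrac1{3\sqrt3}\vartheta\big),
\end{equation}
and give $X$ the metric
\begin{equation}\label{eq:G}
G=\tfrac14(\td\log f)^2+\tfrac14\Tr(\lambda^{-1}\td\lambda)^2+\tfrac12\lambda^{ij}\td\psi_i\td\psi_j+\frac{\Upsilon^2+\lambda^{ij}\Theta_i\Theta_j}{2f}.
\end{equation}
Regard $(\rho,z)$ as cylindrical coordinates on $\R^3$, with axis $\Gamma$, and let $*$ be the Hodge star of the half-plane. The standard reduction of the theory~\cite{BCCGSW,TYI,AKK} states that, for a suitable orientation, solutions \eqref{eq:ansatz} correspond to axisymmetric harmonic maps $\Phi=(\lambda,\psi,\chi,\zeta):\R^3\setminus\Gamma\to X$. The remaining fields are recovered from
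\begin{gather}
\td\omega^i=\rho f^{-1}\lambda^{ij}*\Theta_j,\qquad E=-\rho f^{-1}*\Upsilon,\label{eq:dual}\\
\partial_\rho\sigma=\tfrac12\rho\big(|\partial_\rho\Phi|_G^2-|\partial_z\Phi|_G^2\big),\qquad \partial_z\sigma=\rho\,G(\partial_\rho\Phi,\partial_z\Phi),\label{eq:sigma}
\end{gather}
which are integrable when $\Phi$ is harmonic. Adding a constant to $\sigma$ multiplies all rod vectors by a common factor.

The space $X$ is the non-positively curved symmetric space $G_{2(2)}/SO(4)$, and the 7-dimensional representation embeds it totally geodesically in the positive definite matrices~\cite{BCCGSW,TYI}. Explicitly, in blocks of sizes $1,2,1,2,1$,
\begin{equation}\label{eq:matrix}
\Phi=u^TDu,\qquad D=\diag(f^{-1},\lambda^{-1},1,\lambda,f),\qquad G=\tfrac18\Tr(\Phi^{-1}\td\Phi)^2 ,
\end{equation}
where the unipotent matrix $u(\psi,\chi,\zeta)$ is determined by $u(0)=I$ and
\begin{equation}\label{eq:MC}
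\td u\,u^{-1}=\frac1{\sqrt3}\begin{pmatrix}
0&\td\psi^TJ&\sqrt2\,\Upsilon&\sqrt3\,\Theta^T&0\\
0&0&\sqrt2\,\td\psi&-J\Upsilon&-\sqrt3\,\Theta\\
0&0&0&-\sqrt2\,\td\psi^T&-\sqrt2\,\Upsilon\\
0&0&0&0&J\td\psi\\
0&0&0&0&0\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\end{equation}

We use two kinds of isometries of $X$. A matrix $L\in GL(2,\R)$ acts by
\[
(\lambda,\psi,\chi,\zeta)\mapsto\big(L^T\lambda L,\ L^T\psi,\ (\det L)\chi,\ (\det L)L^T\zeta\big),
\]
which amounts to a linear change of the $\phi^i$ and a rescaling of $t$. Right translations of $u$ preserve $\lambda,\td\psi,\Upsilon,\Theta$, and so do not change $(\mathbf g,F)$ at all. Let $P$ be the group generated by these isometries. The translations of $(\chi,\zeta)$ form a normal subgroup $Z\subset P$.

\subsection{Asymptotic model}

Choose a centre $z_0\in\Gamma$, let $R$ be the distance from it, and set
\[
s_1=R-(z-z_0),\qquad s_2=R+(z-z_0).
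\]
We write $s_j=r_j^2=|w_j|^2$ with $w\in\C^2$, so that $w\mapsto(\rho,z)$ is induced by the Hopf map. Then
\begin{equation}\label{eq:hopf}
\rho=r_1r_2,\quad \td\rho^2+\td z^2=2R(\td r_1^2+\td r_2^2),\quad \rho*\td s_1=\pm s_1\td s_2,\quad \rho*\td s_2=\mp s_2\td s_1 .
\end{equation}
For $e=(1,1)$, $(1,0)$ or $(0,1)$, put $\mu_j=w_j^{e_j}$ and let $\Phi_e$ be the harmonic map with
\[
\lambda=\diag(|\mu_1|^2,|\mu_2|^2),\qquad \psi=\chi=\zeta=0 .
\]
The half-line $s_j=0$ is an axis rod if $e_j=1$ and a horizon rod if $e_j=0$. The map $\bar\Phi=\Phi_{(1,1)}$ describes Minkowski space. A diagonal element of $GL(2,\R)$ takes any given value of $\Phi_e$ to the identity matrix. Consequently $\dist(\Phi,\Phi_e)$ is bounded if $|\mu_1\mu_2|^2/f$ and the quantities
\begin{equation}\label{eq:close}
\frac{\lambda_{ij}}{|\mu_i\mu_j|}-\delta_{ij},\qquad\frac{\psi_j}{|\mu_j|},\qquad\frac{\chi}{|\mu_1\mu_2|},\qquad\frac{\zeta_j}{|\mu_j\mu_1\mu_2|}
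\end{equation}
are bounded, and it is $O(\delta)$ if the quantities \eqref{eq:close} are $O(\delta)$ with $\delta$ small.

We borrow the following term from~\cite{LiSun}.

\begin{definition}\label{def:tame}
An axisymmetric harmonic map $\Phi:\R^3\setminus\Gamma\to X$ is \emph{tame} if:
\begin{itemize}
\item[(a)] Near each point of $\Gamma$ it is at bounded distance from $\mathsf p\Phi_e$, for some $\mathsf p\in P$, some $e$ and some centre.
\item[(b)] There is an $\mathsf n\in Z$ such that, as $R\to\infty$,
\[
\dist(\Phi,\bar\Phi)=O(R^{-3/4})\ \text{ for }z\geq0,\qquad \dist(\Phi,\mathsf n\bar\Phi)=O(R^{-3/4})\ \text{ for }z\leq0 .
\]
\end{itemize}
Tame maps parameterised by a compact metric space form a \emph{family} if they depend continuously on the parameter, locally uniformly off $\Gamma$, and if (a) and (b) hold with $\mathsf p,\mathsf n$ continuous in the parameter and with neighbourhoods, centres, types $e$ and bounds independent of it.
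\end{definition}

The element $\mathsf n$ records the electric charge and the angular momenta. Suppose that a map satisfies $\lambda\geq C^{-1}R\,I$ and $|\psi|\leq CR^{1/2}$ at some point. Measuring the length of a straight path with \eqref{eq:G} shows that the translation by $(\chi_0,\zeta_0)$ moves its value by at most
\begin{equation}\label{eq:move}
C'\big(|\chi_0|R^{-1}+|\zeta_0|R^{-3/2}\big).
\end{equation}
In particular, both estimates in (b) extend to the sector $|z|\leq\frac34R$. A change of centre moves $\bar\Phi$ by $O(R^{-1})$, so (b) does not depend on the centre.

Let $S_\eps\in P$ be the element $L=\sqrt\eps\,I$. It multiplies $(\lambda,\psi,\chi,\zeta)$ by $(\eps,\eps^{1/2},\eps,\eps^{3/2})$. The \emph{rescaling}
\[
\Phi^{(\eps)}(\rho,z)=S_\eps\Phi(\rho/\eps,z/\eps)
\]
fixes the map $\bar\Phi$ centred at the origin, and it preserves tameness and rod vectors. Define the open set
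\[
\mathcal K=\{k\in\R^2:\ k_1k_2\neq0,\ |k_1|+|k_2|>1\}.
\]

\begin{proposition}\label{prop:blocks}
The Schwarzschild solution defines a tame map. For each $k\in\mathcal K$ there is a tame map $\Phi^k$ with rod vectors $(0,1),k,(1,0)$ and corners at $z=\pm1$. These maps form a family over any compact subset of $\mathcal K$.
\end{proposition}

\begin{proof}
Put $\xi=\sin^2\theta$. With centre $z_0=\ell/4$ we have $s_1=(y+\ell)\xi$ and $s_2=y(1-\xi)$. This is a smooth change of coordinates except at the point $(y,\xi)=(0,1)$, which is treated in the same way with centre $-\ell/4$. For Example~\ref{ex:schw}, conditions (a) and (b) are now immediate from \eqref{eq:close}.

Consider a soliton of Proposition~\ref{prop:soliton}. To check (a), use $(1,0)$ and $k$ as a basis, and translate $u$ so that $\psi,\chi,\zeta$ vanish at the corner. By that proposition, $\lambda_{ij}$, $\mathbf g_{tj}$ and $\psi_j$ are smooth in $(s_1,s_2)$ and divisible by $s_j$, and $f/(s_1s_2)$ is smooth and positive. Hence $\omega^i=\lambda^{ij}\mathbf g_{tj}$ and $E$ are smooth. Equations \eqref{eq:dual}, \eqref{eq:hopf} and \eqref{eq:forms} show that $\td\chi$ and $s_j^{-1}\td\zeta_j$ have the form $O(s_2)\td s_1+O(s_1)\td s_2$. Integrating, we get $\chi=O(s_1s_2)$ and $\zeta_j=O(s_js_1s_2)$ near the corner and near each interior point of the two adjacent rods. So (a) follows from \eqref{eq:close}.

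To check (b), return to the basis and gauge of \eqref{eq:CCLP}. For large $y$,
\[
\frac{\lambda_{jj}}{s_j}=1+O(y^{-1}),\qquad \lambda_{12}=O(s_1s_2y^{-3}),\qquad \psi_j=O(s_jy^{-2}),
\]
and $y^2\omega^i$, $yA_t$ and $y\psi_j$ are smooth functions of $(y^{-1},\xi)$. Since $\rho^{-1}*\td y=\pm\td\xi/(\xi(1-\xi))$, equation \eqref{eq:dual} gives
\[
\partial_\xi\chi=O(1),\qquad\partial_\xi\zeta_1=O(\xi),\qquad\partial_\xi\zeta_2=O(1-\xi).
\]
The forms $\Upsilon,\Theta_j,\vartheta$ restrict to zero on the semi-infinite rods, so $\chi$ and $\zeta$ are constant on each of them. Choose these constants to vanish on $\xi=0$, and let $\mathsf n$ be the translation by their values on $\xi=1$. Integrating in $\xi$ from $0$ shows that the quantities \eqref{eq:close} are $O(y^{-1})$ for $\xi\leq\frac12$. Integrating from $1$ shows the same for $\mathsf n^{-1}\Phi$ and $\xi\geq\frac12$. As $R\sim y/2$, this proves (b).

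All these estimates are locally uniform in $(a,b)$. It remains to rescale, to invert \eqref{eq:k}, and to apply $\diag(\pm1,\pm1)$ to reach the other components of $\mathcal K$.
\end{proof}

\subsection{Regularity}

Let $\Phi$ be a harmonic map at bounded distance from $\Phi_e$ on some region. We pull it back to $\C^2$ and remove its singularity by a holomorphic change of frame. Set
\begin{equation}\label{eq:K}
T=\diag\big((\mu_1\mu_2)^{-1},\mu_1^{-1},\mu_2^{-1},1,\mu_1,\mu_2,\mu_1\mu_2\big),\qquad \Phi=T^\dagger KT .
\end{equation}
Then $K$ is Hermitian, and both $K$ and $K^{-1}$ are bounded because $\Phi_e=T^\dagger T$. For any axisymmetric map we have, off $\{w_1w_2=0\}$,
\begin{equation}\label{eq:tension}
\frac R2\,\nabla\cdot(\Phi^{-1}\nabla\Phi)=\sum_j\partial_{\bar w_j}(\Phi^{-1}\partial_{w_j}\Phi)=T^{-1}\Big[\sum_j\partial_{\bar w_j}(K^{-1}\partial_{w_j}K)\Big]T,
\end{equation}
where $\nabla$ refers to $\R^3$. The tension $\tau(\Phi)$ has squared norm $\frac18\Tr[(\nabla\cdot(\Phi^{-1}\nabla\Phi))^2]$, which is unaffected by the conjugation. In particular, $\Phi$ is harmonic if and only if $K$ solves the Hermitian Yang-Mills equation
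\begin{equation}\label{eq:HYM}
\sum_j\partial_{\bar w_j}(K^{-1}\partial_{w_j}K)=0 .
\end{equation}

\begin{lemma}\label{lem:HYM}
Let $B'\Subset B\subset\C^2$ be open. Let $K$ be a smooth Hermitian solution of \eqref{eq:HYM} on $B\setminus\{w_1w_2=0\}$ with $C^{-1}I\leq K\leq CI$. Then $K$ extends smoothly to $B$. If $K'$ is another such solution, then for every $l$
\[
\|K\|_{C^l(B')}\leq C_l,\qquad\|K-K'\|_{C^l(B')}\leq C_l\sup_B|K-K'|,
\]
where $C_l$ depends only on $l,C,B,B'$.
\end{lemma}

\begin{proof}
The equation can be written as
\begin{equation}\label{eq:HYM2}
\Delta_{\R^4}K=4\sum_j(\partial_{w_j}K)^\dagger K^{-1}\partial_{w_j}K ,
\end{equation}
so $\Delta_{\R^4}\Tr K\geq c|\nabla K|^2$ with $c>0$. Hence $\int\varphi^2|\nabla K|^2\leq C'\int|\nabla\varphi|^2$ for test functions $\varphi$ supported off $\{w_1w_2=0\}$. This set has real codimension two, so it can be excised by logarithmic cut-offs whose gradients tend to zero in $L^2_{\rm loc}$. It follows that $K\in W^{1,2}_{\rm loc}(B)$ and that \eqref{eq:HYM} holds weakly on $B$. By~\cite[Proposition 1]{BS}, a weak $W^{1,2}$ solution of \eqref{eq:HYM} with $K$ and $K^{-1}$ bounded is locally $C^{1,\alpha}$, with interior estimates depending only on these bounds. Schauder theory applied to \eqref{eq:HYM2} gives the first inequality. The difference $K-K'$ then solves a homogeneous linear elliptic system with controlled coefficients, which gives the second.
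\end{proof}

\begin{proposition}\label{prop:reg}
Let $\Phi$ be tame. The constants of integration in $\sigma$ and $\omega^i$ can be chosen so that the following hold.
\begin{enumerate}
\item[(i)] There are finitely many rods and each axis rod has a constant rod vector. The first and last rod vectors are $(0,1)$ and $(1,0)$.
\item[(ii)] The rod vectors vary continuously in families. If an axisymmetric harmonic map is within distance $\delta\leq1$ of $\Phi$ on a fixed neighbourhood of a compact interval of $\Gamma$, then it has the same rods there. Up to a common factor, its rod vectors differ from those of $\Phi$ by $O(\delta)$, uniformly in families.
\item[(iii)] If the rod structure is admissible, then the solution \eqref{eq:ansatz} is regular.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The potentials.} Work near a point of $\Gamma$, and apply an element of $P$ so that $\Phi$ is at bounded distance from $\Phi_e$. By Lemma~\ref{lem:HYM}, $K$ is smooth and positive definite. The factors in its block Cholesky decomposition are therefore smooth, and by \eqref{eq:matrix} they are $TuT^{-1}$ and $(T^\dagger)^{-1}DT^{-1}$.

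Above the block diagonal, the entries of $TuT^{-1}$ are $u_{AB}/\mu$, where $\mu=T_{BB}/T_{AA}=w_1^{l_1}w_2^{l_2}$ with $l_j\geq0$. Such an entry transforms like $\bar\mu$ under rotations of the $w_j$. By Taylor's theorem and Whitney's theorem on even functions~\cite{Whitney}, it equals $\bar\mu$ times a smooth function of $s=(s_1,s_2)$, and this division is a continuous linear operation in the $C^\infty$ topology. Hence $u_{AB}/|\mu|^2$ is smooth in $s$. The same reasoning applies to the entries of $D$. We conclude that
\begin{equation}\label{eq:div}
\frac{\lambda_{jj}}{|\mu_j|^2},\qquad\frac f{|\mu_1\mu_2|^2},\qquad\frac{\lambda_{12}}{|\mu_1\mu_2|^2},\qquad\frac{\psi_j}{|\mu_j|^2}
\end{equation}
are smooth in $s$, and that the first two are positive.

Say that a 1-form has \emph{order} $\mu=w_1^{l_1}w_2^{l_2}$ if it is a combination, with coefficients smooth in $s$, of the forms $|\mu|^2\td s_j/s_j$ for $l_j>0$ and $|\mu|^2\td s_j$ for $l_j=0$. The $AB$ entry of $\td u\,u^{-1}$ has order $T_{BB}/T_{AA}$. So by \eqref{eq:MC}, the forms $\td\psi_j$, $\Upsilon$ and $\Theta_j$ have orders $\mu_j$, $\mu_1\mu_2$ and $\mu_j\mu_1\mu_2$. It now follows from \eqref{eq:dual} and \eqref{eq:hopf} that $\td\omega^i$ and $E$ are smooth 1-forms in $s$, and that they restrict to zero on a horizon rod.

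\smallskip
\emph{The conformal factor.} Call a symmetric tensor $Q_{ij}\td r_i\td r_j$ \emph{even} if $Q_{11}$, $Q_{22}$ and $Q_{12}/(r_1r_2)$ are smooth in $s$. The product of two forms of order $\mu$, divided by $|\mu|^2$, is even. Put
\[
x_1=\log(f/\lambda_{22}),\qquad x_2=\log\lambda_{22},\qquad h_j=x_j-e_j\log s_j ,
\]
so that the $h_j$ are smooth in $s$. We have
\[
\Tr(\lambda^{-1}\td\lambda)^2=\td x_1^2+\td x_2^2+2f^{-1}\lambda_{22}^2\big(\td(\lambda_{12}/\lambda_{22})\big)^2 ,
\]
and the last term is even by \eqref{eq:div}. Therefore
\[
\Phi^*G=\tfrac12(\td x_1^2+\td x_1\td x_2+\td x_2^2)-\tfrac12(\td h_1^2+\td h_1\td h_2+\td h_2^2)+Q
\]
with $Q$ even. Define $\nu$ by $e^{2\sigma}f^{-1}(\td\rho^2+\td z^2)=e^{2\nu}(\td r_1^2+\td r_2^2)$. Let $\gamma_j=h_j$ if $e_j=1$, and $\gamma_j=-h_1-h_2$ if $e_j=0$. With $\partial=\partial_{r_1}-i\partial_{r_2}$, equation \eqref{eq:sigma} reads $2\,\partial\sigma\,\partial\log\rho=G(\partial\Phi,\partial\Phi)$. On substituting, the terms quadratic in $\partial\log r_j$ cancel and we are left with
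\[
2\,\partial\nu\,\partial\log\rho=\partial\gamma_1\,\partial\log r_1+\partial\gamma_2\,\partial\log r_2+Q(\partial,\partial).
\]
In terms of $\partial_j=\partial/\partial s_j$, the real and imaginary parts are
\begin{equation}\label{eq:nu}
\begin{aligned}
\partial_1\nu-\partial_2\nu&=\tfrac12(\partial_1\gamma_1-\partial_2\gamma_2)+\tfrac14(Q_{11}-Q_{22}),\\
s_1\partial_1\nu+s_2\partial_2\nu&=\tfrac12(s_2\partial_2\gamma_1+s_1\partial_1\gamma_2)+\tfrac12r_1r_2Q_{12}=:H .
\end{aligned}
\end{equation}
The right-hand sides are smooth in $s$, so $\nu$ is smooth for $s\neq0$. Near $s=0$ the function $\tilde\nu(s)=\int_0^1H(\varsigma s)\,\td\varsigma/\varsigma$ is smooth, since $H(0)=0$, and $\nu-\tilde\nu$ is homogeneous of degree zero. By the first equation $(\partial_1-\partial_2)(\nu-\tilde\nu)$ is bounded, and it is homogeneous of degree $-1$, so it vanishes. Thus $\nu-\tilde\nu$ is constant and $\nu$ is smooth at $s=0$ too.

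The second equation shows that $2\nu-\gamma_j$ is constant on $s_j=0$. If $e_j=1$, the rod vector there is therefore the constant vector
\begin{equation}\label{eq:rodvec}
e^{\nu-h_j/2}\,\partial_{\phi^j}.
\end{equation}
The functions $h_j$ and the form $\td\nu$ are obtained from $K$ by smooth algebraic operations and continuous linear ones. Part (ii) now follows from Lemma~\ref{lem:HYM} by covering the interval with finitely many charts, once the common factor is fixed by the normalisation in (i).

\smallskip
\emph{The asymptotic end.} Take $e=(1,1)$ and $r=|w|$. Let $K_+$ and $K_-$ be the matrices \eqref{eq:K} of $\Phi$ on $z\geq-R/2$ and of $\mathsf n^{-1}\Phi$ on $z\leq R/2$. By (b) and Lemma~\ref{lem:HYM}, applied on rescaled annuli with $K'=I$, we have $K_\pm-I=O(r^{-3/2})$, with the corresponding decay of all derivatives. So $\Delta_{\R^4}K_\pm=O(r^{-5})$ by \eqref{eq:HYM2}.

On the overlap, $K_-=N^\dagger K_+N$, where $N=I+N_0/(w_1w_2)+O(r^{-3})$ for a constant matrix $N_0$. Patch $K_+$ and $K_-$ linearly into a single matrix $\hat K$, using a cut-off function of $z/R$. Then $\Delta_{\R^4}\hat K=r^{-4}Y+O(r^{-5})$. Here $Y$ is a smooth function on $S^3$ of mean zero, since it contains only the torus weights $\pm(1,1)$. Solve $\Delta_{S^3}Y'=Y$. Then $\hat K-I-r^{-2}Y'$ tends to zero and has Laplacian $O(r^{-5})$. Comparison with the superharmonic function $r^{-2}-r^{-3}$ shows that it is $O(r^{-2})$. Hence $K_\pm-I=O(r^{-2})$, again with all derivatives by Lemma~\ref{lem:HYM}.

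We apply the first two steps on rescaled annuli. The fields they produce are the same for $K_+$ and $K_-$. We find that $h_j=O(r^{-2})$, $\td\nu=O(r^{-3})$ and $\td\omega^i=O(r^{-4})$. Choose the constants of integration so that $\nu$ and $\omega^i$ tend to zero. By \eqref{eq:rodvec}, the semi-infinite rods then have rod vectors $(0,1)$ and $(1,0)$. The endpoints of rods are isolated by (a) and lie in a bounded set by (b). This proves (i).

\smallskip
\emph{The spacetime.} Assume that the rod structure is admissible. Near any point of $\Gamma$ we can choose a basis of $\mathbb Z^2$ in which each axis rod $s_j=0$ through that point has rod vector $\partial_{\phi^j}$. This change of basis preserves the properties of \eqref{eq:div}. On such a rod $\lambda_{jj}-e^{2\nu}s_j$ is divisible by $s_j^2$, while $\lambda_{12}$ and $\psi_j$ are divisible by $s_j$. The function $s_j$ and the tensors $s_j\td\phi^j$ and $\td r_j^2+s_j(\td\phi^j)^2$ are smooth in the Cartesian coordinate $r_je^{i\phi^j}$. Off the horizon rods, $\rho^2/f$ is smooth and positive. Hence $(\mathbf g,F)$ extends smoothly over the axis rods and corners. The same expressions, with the estimates on rescaled annuli, give the decay required in Definition~\ref{def:regular}.

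Suppose next that $s_2=0$ is a horizon rod, so that $e=(1,0)$; the other case is symmetric. The $\omega^i$ are constant on it, and after adding multiples of $t$ to the $\phi^i$ they are divisible by $s_2$. Also $\rho^2/f=s_2e^{\gamma_2}$, and $e^{\gamma_2}=\kappa^2e^{2\nu}$ on the rod for a constant $\kappa>0$. In the coordinates $U=-r_2e^{-\kappa t}$ and $V=r_2e^{\kappa t}$ we have
\[
s_2=-UV,\qquad \td r_2^2-\kappa^2s_2\td t^2=-\td U\td V ,
\]
and the forms $s_2\td t$ and $\td s_2\wedge\td t$ are smooth. So $\mathbf g$ extends smoothly across $UV=0$, which is a bifurcate Killing horizon. The same holds for $F$, because $E$ restricts to zero on the rod. Combined with the coordinate $r_1e^{i\phi^1}$, this includes the endpoint of the rod.

Finally, $\mathbf g^{tt}=-f/\rho^2<0$ on the exterior. A causal curve parameterised by $t$ projects to a curve of at most unit speed for the metric $e^{2\sigma}\rho^{-2}(\td\rho^2+\td z^2)$. In this metric the horizon rods and the asymptotic end are infinitely far away. So on a bounded interval of $t$ the curve stays in a compact set, where its speed is bounded. An inextendible causal curve therefore meets every level set of $t$ exactly once.
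\end{proof}

\subsection{Uniqueness and existence}

We need Weinstein's existence theorem together with the estimate that its proof provides.

\begin{theorem}[Weinstein~\cite{W96,W19}]\label{th:weinstein}
Let $\Phi^\sharp:\R^3\setminus\Gamma\to X$ be smooth and axisymmetric. Suppose that $|\tau(\Phi^\sharp)|\leq-\Delta_{\R^3}\mathcal B$, where $\mathcal B$ is a smooth positive function on $\R^3$ that tends to zero at infinity. Then there is exactly one harmonic map $\Phi$ with $\dist(\Phi,\Phi^\sharp)\leq\mathcal B$, and it is axisymmetric.
\end{theorem}

We recall the argument. Since $X$ is simply connected and non-positively curved, any two maps satisfy $\Delta_{\R^3}\dist(\Phi,\Phi')\geq-|\tau(\Phi)|-|\tau(\Phi')|$ weakly. Exhaust $\R^3\setminus\Gamma$ by smooth bounded domains, and solve the Dirichlet problem on each with boundary values $\Phi^\sharp$~\cite{Hamilton}. By the maximum principle these solutions lie within $\mathcal B$ of $\Phi^\sharp$, so a subsequence converges by interior estimates. The distance between two harmonic maps as in the theorem is bounded and subharmonic off the polar set $\Gamma$, and it tends to zero at infinity. Hence it vanishes. Uniqueness implies axisymmetry.

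\subsection{Model map}

We now insert one tame map at a corner of another.

\begin{proposition}\label{prop:glue}
Let $\Phi$ and $\Psi$ be families of tame maps with the same parameter space. Suppose that $\Phi$ has a corner at $z=0$, with continuously chosen rod vectors $v_-$ on its left and $v_+$ on its right. For all small $\eps>0$ there is a family of tame maps $\Phi_\eps$ whose rods are those of $\Phi$, except that this corner is replaced by the finite rods of $\Psi$, scaled by $\eps$, and their endpoints. As $\eps\to0$, uniformly in the parameter and up to sign:
\begin{itemize}
\item the rod vector of a rod inherited from $\Phi$ tends to its original value;
\item the rod vector of a rod inherited from $\Psi$, where it was $(k_1,k_2)$, tends to $k_1v_++k_2v_-$.
\end{itemize}
\end{proposition}

\begin{proof}
Constants below are independent of $\eps$ and of the parameter.

\smallskip
\emph{Normalisation at the corner.} Apply an element of $P$ so that $\Phi$ is at bounded distance from $\bar\Phi$ near the corner. The seven entries of $T$ are distinct characters of the torus, so the equivariance of $K$ forces $K(0)$ to be diagonal. It lies in $X$, because $K(w)$ does for positive real $w$. After applying a diagonal element of $GL(2,\R)$ we may thus assume that $K(0)=I$, and that $v_+$ and $v_-$ are positive multiples of $(1,0)$ and $(0,1)$. By \eqref{eq:rodvec} the two multiples are equal. The element $\mathsf p_0\in P$ used so far is continuous in the parameter by Lemma~\ref{lem:HYM}. We write $\Phi$ for the transformed map, and will undo $\mathsf p_0$ at the end. Since $K$ is smooth,
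\begin{equation}\label{eq:out}
\dist(\Phi,\bar\Phi)\leq CR^{1/2}\qquad\text{for small }R .
\end{equation}

\smallskip
\emph{The three pieces.} Let $\mathsf n\in Z$ be the element in (b) for $\Psi$, and put $\mathsf n_\eps=S_\eps\mathsf nS_\eps^{-1}$. This translates $\chi$ by $O(\eps)$ and $\zeta$ by $O(\eps^{3/2})$. For $R/\eps$ large,
\begin{equation}\label{eq:in}
\begin{aligned}
\dist(\Psi^{(\eps)},\bar\Phi)&\leq C(\eps/R)^{3/4}&&\text{on }z\geq-\tfrac34R,\\
\dist(\Psi^{(\eps)},\mathsf n_\eps\bar\Phi)&\leq C(\eps/R)^{3/4}&&\text{on }z\leq\tfrac34R .
\end{aligned}
\end{equation}
So we must match $\Psi^{(\eps)}$ to $\Phi$ on the right and to $\mathsf n_\eps\Phi$ on the left. On the sector $|z|\leq\frac34R$, the map $\Phi$ is at bounded distance from $\bar\Phi$ for $R\leq1$ and from $\mathsf p_0\bar\Phi$ for $R\geq1$. Hence \eqref{eq:move} applies on the whole sector and gives
\begin{equation}\label{eq:mid}
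\dist(\Phi,\mathsf n_\eps\Phi)\leq C\eps/R\qquad\text{on }|z|\leq\tfrac34R,\ R\geq\eps .
\end{equation}

Let $R_\eps=\eps^{3/5}$, the radius at which the bounds in \eqref{eq:out} and \eqref{eq:in} are both $O(\eps^{3/10})$. Fix a smooth function $\eta:\R\to[0,1]$ equal to $0$ on $(-\infty,-\frac14]$ and to $1$ on $[\frac14,\infty)$. Write $[\Phi',\Phi'']_\varsigma=\Phi'(\Phi'^{-1}\Phi'')^\varsigma$ for the geodesic from $\Phi'$ to $\Phi''$, which lies in $X$. Our model map is
\begin{equation}\label{eq:model}
\Phi^\sharp=\Big[\Psi^{(\eps)},\ [\mathsf n_\eps\Phi,\Phi]_{\eta(z/R)}\Big]_{\eta(\log(R/R_\eps))}.
\end{equation}

\smallskip
\emph{Estimate of the tension.} The tension vanishes except where $|\log(R/R_\eps)|\leq\frac14$, or where $|z|\leq R/4$ and $R\geq R_\eps$. Take such a point of the closed half-plane and consider the disc of radius $R/10$ about it. By \eqref{eq:out}--\eqref{eq:mid}, those of the three harmonic maps that enter \eqref{eq:model} on this disc are within $\delta=C(\eps/R)^{3/4}$ of one another. They are also at uniformly bounded distance from one of $\bar\Phi$, $\mathsf n_\eps\bar\Phi$ and $\mathsf p_0\bar\Phi$.

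Undo that isometry, rescale to $R=1$, and pass to the matrices $K$ of \eqref{eq:K}. By Lemma~\ref{lem:HYM}, on a smaller disc these are bounded in $C^2$ and differ by $O(\delta)$ in $C^2$. Geodesic interpolation commutes with \eqref{eq:K}, and the rescaled cut-offs have bounded derivatives on $\C^2$. So the matrix $K$ of $\Phi^\sharp$ is within $O(\delta)$ in $C^2$ of a solution of \eqref{eq:HYM}. Using \eqref{eq:tension} and scaling back, we get $|\tau(\Phi^\sharp)|\leq C\delta R^{-2}$, right up to the axis. Thus, everywhere,
\[
|\tau(\Phi^\sharp)|\leq C\eps^{3/4}(R^2+R_\eps^2)^{-11/8}.
\]
Now $-\Delta_{\R^3}(R^2+R_\eps^2)^{-3/8}\geq\frac3{16}(R^2+R_\eps^2)^{-11/8}$. Theorem~\ref{th:weinstein} therefore gives a harmonic map $\Phi_\eps$ with
\begin{equation}\label{eq:est}
\dist(\Phi_\eps,\Phi^\sharp)\leq C\eps^{3/4}(R^2+R_\eps^2)^{-3/8}\leq C\eps^{3/10}.
\end{equation}

\smallskip
\emph{Tameness.} Near each point of $\Gamma$, the map $\Phi_\eps$ is at bounded distance from $\mathsf n_\eps\Phi$, $\Psi^{(\eps)}$ or $\Phi$. It thus inherits (a) and has the stated rods. By \eqref{eq:mid}, \eqref{eq:est} and the normality of $Z$, the map $\mathsf p_0^{-1}\Phi_\eps$ satisfies (b). For fixed $\eps$, the bounds are uniform and the group elements are continuous in the parameter. If a sequence of parameters converges, then by \eqref{eq:est} and interior estimates every subsequence of the corresponding maps has a further subsequence that converges off $\Gamma$. The limit is harmonic and satisfies \eqref{eq:est} for the limiting parameter, so it is determined by the uniqueness in Theorem~\ref{th:weinstein}. Hence the maps $\mathsf p_0^{-1}\Phi_\eps$ form a family.

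\smallskip
\emph{Rod vectors.} We apply Proposition~\ref{prop:reg}(ii) three times, with $\delta=C\eps^{3/10}$. First compare $\Phi_\eps$ with $\Phi$ near a compact interval in $z>0$ that meets all the rods of $\Phi$ on that side. Next compare $\Phi_\eps^{(1/\eps)}$ with $\Psi$ near a compact interval that meets all the rods of $\Psi$. Last, compare $\mathsf n_\eps^{-1}\Phi_\eps$ with $\Phi$ in the same way in $z<0$, noting that $\mathsf n_\eps$ does not affect rod vectors. Each comparison determines the rod vectors concerned up to a common factor and an error $O(\delta)$.

The first factor tends to $1$, because the last rod vector is fixed by Proposition~\ref{prop:reg}(i). The first two comparisons share a rod, along which the rod vector is constant. So the second factor tends to the number that takes $(1,0)$ to $v_+$. The same number takes $(0,1)$ to $v_-$. The last two comparisons also share a rod, so the third factor tends to $1$. Undoing $\mathsf p_0$ completes the proof.
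\end{proof}

\section{Black lenses}\label{sec4}

\begin{proof}[Proof of Theorem~\ref{th:rods}]
Let $v_0,\dots,v_n$ be the given rod vectors. If $n=1$, Minkowski space or Example~\ref{ex:schw} is the required solution, so assume that $n\geq2$.

We first decide the order in which the rods will be inserted. The vectors $v_1,\dots,v_{n-1}$ are integral and parallel to neither coordinate axis, so their Euclidean lengths exceed $1=|v_0|=|v_n|$. A longest vector $v_i$ in the sequence is therefore an interior one. Write
\[
v_i=k_1v_{i+1}+k_2v_{i-1}.
\]
Pairwise independence gives $k_1k_2\neq0$ and makes the triangle inequality strict, so $|v_i|<(|k_1|+|k_2|)|v_i|$. Thus $k\in\mathcal K$. Delete $v_i$ and repeat. Read backwards, this builds the sequence from $(v_0,v_n)$ by $n-1$ insertions, each with coefficients in $\mathcal K$.

Since $\mathcal K$ is open, the same order of insertions works for every real sequence $\mathbf v$ in a closed ball $\mathcal Y\subset\R^{2(n-1)}$, of some small radius $\delta$, about $\mathbf v_*=(v_1,\dots,v_{n-1})$. The vectors $v_0$ and $v_n$ are kept fixed. The coefficients of each insertion are a continuous function $k:\mathcal Y\to\mathcal K$.

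Start with the constant family $\bar\Phi$ over $\mathcal Y$. For each insertion in turn, apply Proposition~\ref{prop:glue} at the relevant corner, with $\Psi=\Phi^{k(\mathbf v)}$ from Proposition~\ref{prop:blocks}. Then, at each corner where the rod structure prescribes a horizon, apply it again with $\Psi$ the Schwarzschild map. At each step the error in the rod vectors is at most a fixed multiple of the previous error, plus a term that tends to zero with the new $\eps$. The multiple depends only on the functions $k$. By choosing the finitely many scales successively small enough, we obtain a family of tame maps over $\mathcal Y$ with the prescribed pattern of corners and horizon rods, whose interior rod vectors $\mathbf V(\mathbf v)$ satisfy
\[
|\mathbf V(\mathbf v)-\mathbf v|\leq\delta\qquad\text{for all }\mathbf v\in\mathcal Y .
\]
For small $\delta$ this inequality fixes their signs, and $\mathbf V$ is continuous by Proposition~\ref{prop:reg}(ii).

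The map $\mathbf v\mapsto\mathbf v_*+\mathbf v-\mathbf V(\mathbf v)$ takes $\mathcal Y$ to itself. By Brouwer's theorem it has a fixed point, and there $\mathbf V(\mathbf v)=\mathbf v_*$. The corresponding tame map has exactly the given admissible rod structure, so it defines a regular solution by Proposition~\ref{prop:reg}(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lens}]
Let $q_0/p_0=0/1,\ q_1/p_1,\ \dots,\ q_{n-1}/p_{n-1}=q/p$ be the convergents of the continued fraction of $q/p$. Put $v_i=(q_i,p_i)$ for $i<n$, and $v_n=(1,0)$. These vectors are primitive. They are pairwise independent because the convergents are distinct rational numbers, and $\det(v_{i-1},v_i)=\pm1$ for $0<i<n$. Place a horizon rod between $v_{n-1}=(q,p)$ and $v_n=(1,0)$, and let all other consecutive pairs meet at corners. This rod structure is admissible and has a single horizon, with cross-section $L(p,q)$. Theorem~\ref{th:rods} provides a regular solution. Its horizon is bifurcate and hence non-degenerate.
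\end{proof}

\begin{example}
For $L(p,1)$ the rod vectors are $(0,1),(1,p),(1,0)$. This is the rod structure that is excluded in vacuum by~\cite{LT}. Our solution is close to the soliton with $k=(1,p)$, which has one smooth corner and one $\mathbb Z_p$ orbifold point. The orbifold point is replaced by a small black hole, modelled on a $\mathbb Z_p$ quotient of the Schwarzschild solution.
\end{example}

\begin{remark}
Any finite list of $N$ lens spaces and 3-spheres occurs as the horizon of a regular solution. Start from the rod vectors $(0,1),(1,1),\dots,(N-1,1),(1,0)$. Each consecutive pair is a basis of $\mathbb Z^2$. Between the two vectors of a pair, insert either a horizon rod alone or the rod structure of the last proof written in that basis. The inserted vectors lie in disjoint open cones, so Theorem~\ref{th:rods} applies.
\end{remark}

\begin{remark}
Pairwise independence was used only to find an order of insertions with coefficients in $\mathcal K$, and the proof applies whenever such an order exists. It is not a necessary condition, as the black ring shows. We do not know whether every admissible rod structure is realised in minimal supergravity.
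\end{remark}

\begin{thebibliography}{99}

\bibitem{AKK} A.~Alaee, M.~Khuri and H.~Kunduri, {\it Existence and uniqueness of stationary solutions in 5-dimensional minimal supergravity}, Math. Res. Lett. \textbf{29} (2022), 1279--1346.

\bibitem{BS} S.~Bando and Y.-T.~Siu, {\it Stable sheaves and Einstein-Hermitian metrics}, in: Geometry and Analysis on Complex Manifolds, World Scientific (1994), 39--50.

\bibitem{BCCGSW} A.~Bouchareb, G.~Cl\'ement, C.-M.~Chen, D.~V.~Gal'tsov, N.~G.~Scherbluk and T.~Wolf, {\it $G_2$ generating technique for minimal $D=5$ supergravity and black rings}, Phys. Rev. D \textbf{76} (2007), 104032.

\bibitem{BL} V.~Breunh\"older and J.~Lucietti, {\it Moduli space of supersymmetric solitons and black holes in five dimensions}, Commun. Math. Phys. \textbf{365} (2019), 471--513.

\bibitem{CRT} D.~Cassani, A.~Ruip\'erez and E.~Turetta, {\it Decoupling saddles of the gravitational index and the Farey tail}, arXiv:2608.25438.

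\bibitem{ChenTeo} Y.~Chen and E.~Teo, {\it A rotating black lens solution in five dimensions}, Phys. Rev. D \textbf{78} (2008), 064062.

\bibitem{CCLP} Z.-W.~Chong, M.~Cveti\v{c}, H.~L\"u and C.~N.~Pope, {\it General non-extremal rotating black holes in minimal five-dimensional gauged supergravity}, Phys. Rev. Lett. \textbf{95} (2005), 161301.

\bibitem{CCBM} G.~Comp\`ere, K.~Copsey, S.~de Buyl and R.~B.~Mann, {\it Solitons in five dimensional minimal supergravity: local charge, exotic ergoregions, and violations of the BPS bound}, JHEP \textbf{12} (2009), 047.

\bibitem{ER} R.~Emparan and H.~S.~Reall, {\it A rotating black ring solution in five dimensions}, Phys. Rev. Lett. \textbf{88} (2002), 101101.

\bibitem{Evslin} J.~Evslin, {\it Geometric engineering 5d black holes with rod diagrams}, JHEP \textbf{09} (2008), 004.

\bibitem{GS} G.~J.~Galloway and R.~Schoen, {\it A generalization of Hawking's black hole topology theorem to higher dimensions}, Commun. Math. Phys. \textbf{266} (2006), 571--576.

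\bibitem{Hamilton} R.~S.~Hamilton, {\it Harmonic maps of manifolds with boundary}, Lecture Notes in Mathematics \textbf{471}, Springer (1975).

\bibitem{HKWX} Q.~Han, M.~Khuri, G.~Weinstein and J.~Xiong, {\it Kerr black hole uniqueness}, arXiv:2608.23325.

\bibitem{HY} S.~Hollands and S.~Yazadjiev, {\it Uniqueness theorem for 5-dimensional black holes with two axial Killing fields}, Commun. Math. Phys. \textbf{283} (2008), 749--768.

\bibitem{KR} M.~Khuri and J.~Rainone, {\it Black lenses in Kaluza-Klein matter}, Phys. Rev. Lett. \textbf{131} (2023), 041402.

\bibitem{KWY} M.~Khuri, G.~Weinstein and S.~Yamada, {\it Stationary vacuum black holes in 5 dimensions}, Comm. Partial Differential Equations \textbf{43} (2018), 1205--1241.

\bibitem{Kronheimer} P.~B.~Kronheimer, {\it Monopoles and Taub-NUT metrics}, M.Sc. thesis, Oxford (1985).

\bibitem{KLlens} H.~K.~Kunduri and J.~Lucietti, {\it Supersymmetric black holes with lens-space topology}, Phys. Rev. Lett. \textbf{113} (2014), 211101.

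\bibitem{KL} H.~K.~Kunduri and J.~Lucietti, {\it On the existence of toric ALE and ALF gravitational instantons}, arXiv:2604.15159.

\bibitem{LiSun} M.~Li and S.~Sun, {\it Gravitational instantons and harmonic maps}, arXiv:2507.15284.

\bibitem{LT} J.~Lucietti and F.~Tomlinson, {\it On the nonexistence of a vacuum black lens}, JHEP \textbf{02} (2021), 005.

\bibitem{MP} R.~C.~Myers and M.~J.~Perry, {\it Black holes in higher dimensional space-times}, Ann. Phys. \textbf{172} (1986), 304--347.

\bibitem{ST} R.~Suzuki and S.~Tomizawa, {\it A capped black hole in five dimensions}, Phys. Rev. D \textbf{109} (2024), L121503.

\bibitem{TN} S.~Tomizawa and M.~Nozawa, {\it Supersymmetric black lenses in five dimensions}, Phys. Rev. D \textbf{94} (2016), 044037.

\bibitem{TYI} S.~Tomizawa, Y.~Yasui and A.~Ishibashi, {\it Uniqueness theorem for charged rotating black holes in five-dimensional minimal supergravity}, Phys. Rev. D \textbf{79} (2009), 124023.

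\bibitem{Ward} R.~S.~Ward, {\it Stationary axisymmetric space-times: a new approach}, Gen. Rel. Grav. \textbf{15} (1983), 105--109.

\bibitem{W96} G.~Weinstein, {\it Harmonic maps with prescribed singularities into Hadamard manifolds}, Math. Res. Lett. \textbf{3} (1996), 835--844.

\bibitem{W19} G.~Weinstein, {\it Harmonic maps with prescribed singularities and applications in general relativity}, arXiv:1902.01576.

\bibitem{Whitney} H.~Whitney, {\it Differentiable even functions}, Duke Math. J. \textbf{10} (1943), 159--160.

\bibitem{Witten} L.~Witten, {\it Static axially symmetric solutions of self-dual $SU(2)$ gauge fields in Euclidean four-dimensional space}, Phys. Rev. D \textbf{19} (1979), 718--720.

\end{thebibliography}
\end{document}
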